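\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\boZ}{\mathbb Z}
\newcommand{\boQ}{\mathbb Q}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\rarrow}{\longrightarrow}
\DeclareMathOperator{\cd}{cd}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rems}[thm]{Remarks}

\begin{document}

\title{Infinite torsion subgroups of two-dimensional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We construct a finitely presented group that acts properly and
cocompactly on a contractible two-dimensional complex and contains
an infinite free Burnside group.
 More generally, a group with a recursive combinatorially aspherical
presentation of bounded exponents embeds into a group with a finite
combinatorially aspherical presentation.
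 We also show that the subgroups of two-dimensional groups of type $\FP$
over~$\boQ$ are exactly the countable groups of rational cohomological
dimension at most two.
 In particular, one group of type $\FP$ over~$\boQ$ can contain all
the countable locally finite groups.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

 A group with a finite classifying space is torsion-free.
 For groups with torsion, there are two standard substitutes for this
finiteness condition.
 The geometric one asks for a proper cocompact action on a contractible
complex.
 The weaker homological one, called \emph{type\/ $\FP$ over\/~$\boQ$},
asks for a finite resolution of the trivial module~$\boQ$ by finitely
generated projective modules over the rational group algebra.
 Both conditions allow finite subgroups.
 How much more torsion do they allow?

 The known results in this direction are restrictions.
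 Torsion subgroups of hyperbolic groups are finite.
 The same assertion for groups acting properly and cocompactly on CAT(0)
spaces is a well-known problem, and it was proved for two-dimensional
complexes by Norin, Osajda, and Przytycki~\cite{NOP}.
 On the homological side, Kropholler~\cite{Kro} bounded the orders of
finite subgroups in any group of type $\FP_\infty$ over~$\boZ$ and of
finite rational cohomological dimension.
 Leary and Nucinkis~\cite{LN} extended his theorem, and suggested that
type $\FP$ over~$\boQ$ might be enough for such a bound.

 We show that neither of the two conditions excludes infinite torsion
subgroups, even in dimension two.
 By Corollary~\ref{burnside-cor}, for every $m\ge2$ and every
sufficiently large odd~$n$, the free Burnside group $B(m,n)$ embeds
into a finitely presented group acting properly and cocompactly on
a contractible $2$-complex.
 So contractibility cannot replace the curvature assumption
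in~\cite{NOP}, and the hypotheses of Kropholler's theorem do not make
torsion subgroups finite.
 We know of no earlier example, in any dimension, of an infinite torsion
subgroup in a group acting properly and cocompactly on a contractible
complex.

 For the homological condition, the answer in dimension two is complete.
 Theorem~\ref{rational-thm} provides a finite $2$-complex $Y$ such that
\emph{every} countable group $E$ with $\cd_\boQ E\le2$ embeds into
the deck group of a $\boQ$-acyclic regular cover of~$Y$.
 Such deck groups are of type $\FP$ over~$\boQ$.
 One of them contains all the countable locally finite groups
(Corollary~\ref{locally-finite-cor}), so the bound suggested
in~\cite{LN} fails.

 Both results come from embedding theorems in the tradition of
Higman~\cite{Hig2}.
 Leary~\cite{Le2} embedded any countable group into a group of
type~$\FP_2$, and Bartholdi and Mikhailov~\cite{BM} recently did
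the same for type~$\FP_n$.
 A group of type $F_\infty$ containing all the finitely presented groups
is constructed in~\cite{OAI}; its dimension is necessarily infinite.
 The closest result with control of dimension is Sapir's
theorem~\cite{Sap} on aspherical presentations, which concerns
torsion-free groups only.
 Our Theorem~\ref{recursive-thm} is a relative version of Sapir's
theorem, and Theorem~\ref{proper-powers-thm} extends it to presentations
with proper powers.
 We use Sapir's theorem in the proofs, applying it to an auxiliary
torsion-free group.

 Let us describe the method and its sources.
 An arbitrary countable set of relations is first placed inside
a family of relations that depend on a parameter in a uniform way.
 Each member of the family is supplied with a \emph{switch}, so that
it has the effect of the given relation when the switch is on, and of
a harmless amalgamation when it is off.
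 The whole family, switches included, is then generated from finitely
many relations by stable letters.
 The switch is modelled on the test groups of Adian and
Rabin~\cite{Rab}.
 The idea of killing a selection of acyclic subgroups in a fixed group
is due to Leary~\cite{Le1}, who built on the work of Bestvina and
Brady~\cite{BB}.
 The idea of giving each polygon of a complex its own stable letter is
taken from Brown and Leary~\cite{BL}.
 In place of the Morse theory and small cancellation theory of these
papers, our constructions use graphs of groups; the necessary facts are
collected in the Appendix.

\section{Basic Properties of Acyclic Models}

 Let $k$ be a nonzero commutative ring; the cases of interest are
$k=\boZ$ and $k=\boQ$.
 A \emph{$k$-model} of a group $B$ is a connected CW complex $X$ together
with a surjection $\pi_1X\rarrow B$ such that the corresponding regular
cover of $X$ is $k$-acyclic.
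 The model is \emph{faithful} if this surjection is an isomorphism.
 Thus a faithful $\boZ$-model is the same thing as an aspherical complex.
 A complex homotopy equivalent to a $k$-model of $B$ is again
a $k$-model of~$B$.

 Unless they are covers, our complexes have one vertex.
 A \emph{rose} is a wedge of circles, and $F(\dots)$ denotes the free
group on the indicated letters.
 Given a complex $W$, we write
$$
 \langle W;\ z_i\mid R_j\rangle
$$
for the complex obtained from $W$ by attaching edges~$z_i$ and then
$2$-cells along loops~$R_j$.
 Its homotopy type relative to $W$ depends only on the homotopy classes
of the~$R_j$.
 It does not change if we eliminate an edge together with a $2$-cell
expressing this edge in terms of the other ones.

 All the constructions below are performed relative to a subcomplex
such as~$W$.
 Whenever a model of $B$ is turned into a model of a group containing
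$B$, the inclusion of groups commutes with the maps from~$\pi_1W$.

\begin{lem} \label{moves-lemma}
 Let $X=\langle W;\ z_i\mid R_j\rangle$ be a $k$-model of~$B$.
 The following operations produce $k$-models, which are faithful if
$X$ is. \par
\textup{(a)} Choose some of the edges~$z_i$.
 Replace each of them by two edges $m_i$, $n_i$, substituting $m_in_i$
for~$z_i$ in the relations.
 The result is a model of $B*F(m_i)$.
 In this group, both $(m_i)$ and $(n_i)$ are free bases of subgroups.
\par
\textup{(b)} Let\/ $\Psi$ be a finitely generated free group.
 Suppose that some of the edges~$z_i$ are indexed as $z(w)$,
\,$w\in\Psi$, and form a free basis of a subgroup $C\subset B$.
 Replace them by one edge~$z$ and edges for a basis of\/~$\Psi$,
substituting $wzw^{-1}$ for~$z(w)$.
 The result is a model of $B*_C(\langle z\rangle*\Psi)$. \par
\textup{(c)} Choose some of the relations~$R_j$, each written as
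a product of loops $c_1\dotsm c_L$.
 Replace each of them by new edges $s_0$,~\dots, $s_{L-1}$, $s_L=s_0$
and the relations $s_{l-1}c_ls_l^{-1}$, \,$1\le l\le L$.
 The result is a model of the free product of $B$ with the free group on
the letters~$s_0$, one for each chosen relation.
 In this group, $s_l=s_0c_1\dotsm c_l$.
\end{lem}

\begin{proof}
 Part~(a): the new complex is obtained from the wedge of $X$ and
the rose on the letters~$m_i$ by the change of basis $n_i=m_i^{-1}z_i$.
 The group $B*F(m_i)$ has an automorphism fixing $B$ and taking $m_i$
to~$n_i$, so the $n_i$ are free as well.

 Part~(b): the elements $wzw^{-1}$ form a free basis of a subgroup in
$\langle z\rangle*\Psi$.
 The new complex is the pushout of $X$ and the rose of
$\langle z\rangle*\Psi$ along the rose on the letters~$z(w)$, so
Corollary~\ref{pushout-cor} applies.

 Part~(c): eliminating $s_1$,~\dots, $s_{L-1}$ leaves the relation
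$s_0c_1\dotsm c_Ls_0^{-1}$.
 Hence the new complex is homotopy equivalent to the wedge of $X$ and
the rose on the letters~$s_0$.
\end{proof}

 The next lemma recalls the construction of Higman~\cite{Hig1}.

\begin{lem} \label{higman-lemma}
\textup{(a)} The complex
$$
 \Lambda=\langle a,b,c\mid aba^{-1}b^{-2},\ bcb^{-1}c^{-2}\rangle
$$
is aspherical, and the elements $a$, $c$ freely generate a subgroup
of\/~$\pi_1\Lambda$. \par
\textup{(b)} The complex
$$
 H=\langle h_1,h_2,h_3,h_4\mid
 h_ih_{i+1}h_i^{-1}h_{i+1}^{-2},\ i\in\boZ/4\rangle
$$
is aspherical and acyclic, and $h_1$ has infinite order in\/~$\pi_1H$.
\end{lem}

\begin{proof}
 Each relation of $\Lambda$ defines an HNN extension of an infinite
cyclic group, and $\Lambda$ is the union of the two corresponding
aspherical complexes along the circle~$b$.
 So $\Lambda$ is aspherical.
 In the first extension we have $\langle a\rangle\cap\langle b\rangle=1$,
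and in the second one $\langle c\rangle\cap\langle b\rangle=1$.
 Freeness follows from the normal form in the amalgam.
 The complex $H$ is the union of two copies of $\Lambda$ along the rose
on $h_1$ and~$h_3$, and its cellular differential from degree~$2$ to
degree~$1$ is bijective.
\end{proof}

\section{Uniform Systems of Relations}

 In this section we replace certain infinite families of relations by
finite ones, at the cost of enlarging the group.
 Fix a finitely generated free group~$\Phi$.

 A \emph{coefficient} on a complex $W$ consists of a finitely generated
free group~$A$, a cellular map from the rose of $A$ to~$W$,
a homomorphism $\lambda\colon\Phi\rarrow A$, and an element $a\in A$.
 We call $A$ the \emph{coefficient group}.
 The \emph{value} of the coefficient at $w\in\Phi$ is
$$
 c(w)=\lambda(w)\,a\,\lambda(w)^{-1},
$$
viewed as a loop in~$W$.
 The inverse of a coefficient is obtained by inverting~$a$.
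 If $\lambda$ is trivial, the value does not depend on~$w$.

 A \emph{uniform system} over $W$ is a finite set of words $R_r$ in
finitely many variables~$z_j$ and finitely many coefficients.
 Denote by $R_r(w)$ the result of substituting new letters $z_j(w)$ for
the variables and the values at~$w$ for the coefficients.
 The \emph{complex of the system} is
$$
 \langle W;\ z_j(w)\mid R_r(w)\rangle,
$$
where $w$ ranges over the whole group~$\Phi$.

 We begin with one triangular relation.
 Let $c(w)=\lambda(w)a\lambda(w)^{-1}\in A$ be as above, and let
$A'=\langle s'\rangle*\Phi$ and $A''=\langle s''\rangle*\Phi$ be two
further free groups, each with its own copy of~$\Phi$.
 Put $s'(w)=ws'w^{-1}\in A'$ and $s''(w)=ws''w^{-1}\in A''$.
 Let $Z$ be obtained from the rose $Z^1$ of $A'*A*A''$ by attaching
$2$-cells along the loops
$$
 T(w)=s'(w)\,c(w)\,s''(w)^{-1},\qquad w\in\Phi.
$$

\begin{lem} \label{triangle-lemma}
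\textup{(a)} Put $D=A*F(s'(w)\colon w\in\Phi)$.
 Let $C'$ and $C''\subset D$ be the free subgroups with the bases
$(s'(w))$ and $(s'(w)c(w))$.
 Then $Z$ is a faithful $k$-model of the group
$J=A'*_{C'}D*_{C''}A''$. \par
\textup{(b)} There is a complex $\widehat Z\supset Z$ which is
a faithful $k$-model of a group containing~$J$, and which deformation
retracts onto a finite two-dimensional subcomplex containing~$Z^1$.
\end{lem}

\begin{proof}
 Part~(a): first treat $s'(w)$ and $s''(w)$ as edges, attached to
the rose of $A$ together with the cells~$T(w)$.
 Eliminating the edges $s''(w)$ shows that this complex is a faithful
model of~$D$.
 Now apply Lemma~\ref{moves-lemma}(b) twice.

 Part~(b): let $g$ be an element of the basis of~$\Phi$.
 Consider the automorphism of $A'*A*A''$ acting on $A$ by conjugation
with~$\lambda(g)$, and on each of $A'$ and $A''$ by conjugation with
its own copy of~$g$.
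 It takes $T(w)$ to $T(gw)$, so it induces an automorphism of~$J$.
 Realize it by a cellular map $f_g\colon Z\rarrow Z$ whose restriction
to the cell $T(w)$ is a homotopy in $Z^1$ followed by the characteristic
map of the cell~$T(gw)$.
 Let $\widehat Z$ be the union of the mapping tori of all the~$f_g$
along~$Z$.
 By Proposition~\ref{gluing-prop}, it is a faithful model of
a multiple HNN extension of~$J$.

 Let $Z^0\subset\widehat Z$ be the union of the mapping tori of
the restrictions $f_g|_{Z^1}$ and the single cell~$T(1)$.
 This is a finite $2$-complex.
 In the mapping tori of~$Z^1$, the loops $T(w)$ and $T(gw)$ are freely
homotopic.
 Hence all the loops $T(w)$ are null-homotopic in~$Z^0$, and
$\pi_1Z^0=\pi_1\widehat Z$.

 The cells outside $Z^0$ are the $2$-cells $T(w)$, \,$w\ne1$, and one
$3$-cell for every pair $(g,w)$.
 In the relative chain complex of the universal covers, the boundary of
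this $3$-cell has the form $\pm\gamma T(w)\pm\gamma'T(gw)$, where
$\gamma$, $\gamma'\in\pi_1\widehat Z$ and $T(1)$ is read as zero.
 The graph with the vertices $w\in\Phi$ and the edges $\{w,gw\}$ is
a tree.
 Match each vertex $w\ne1$ with the first edge on its path to~$1$.
 With respect to this bijection and the distance from~$1$, the relative
differential is triangular with invertible diagonal entries.
 So it is an isomorphism, and $Z^0$ is a deformation retract of
$\widehat Z$ by Whitehead's theorem.
\end{proof}

\begin{prop} \label{uniform-prop}
 For any uniform system over $W$, there is a complex $Y$, obtained from
$W$ by attaching finitely many $1$-cells and $2$-cells, with
the following property.
 Suppose that the complex $X$ of the system is a $k$-model of
a group~$B$, and that all the coefficient groups map injectively
to~$B$.
 Then $Y$ is a $k$-model of a group containing~$B$.
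 This model is faithful if $X$ is.
\end{prop}

\begin{proof}
 We modify $X$ in three steps, none of which depends on $k$ or~$B$.

 First we remove the variables.
 Split every edge $z_j(w)$ as $m_j(w)n_j(w)$ by
Lemma~\ref{moves-lemma}(a).
 Then apply Lemma~\ref{moves-lemma}(b) to each of the finitely many
families $(m_j(w))_{w\in\Phi}$ and $(n_j(w))_{w\in\Phi}$.
 Each family becomes the family of values of a coefficient, whose group
embeds into the resulting amalgam.
 So, after wedging $W$ with a finite rose and enlarging~$B$, we may
assume that
$$
 X=\langle W\mid R_r(w)\rangle,\qquad
 R_r(w)=c_{r,1}(w)\dotsm c_{r,L_r}(w),
$$
where the $c_{r,l}$ are coefficients.
 Inserting trivial coefficients, we may also assume that $L_r\ge2$.

 Next we pass to triangles.
 Apply Lemma~\ref{moves-lemma}(c) to all the relations $R_r(w)$.
 We get new edges $s_{r,l}(w)$, \,$l\in\boZ/L_r$, and a model of
the group $B'=B*F(s_{r,0}(w))$.
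 The element $s_{r,l}(w)$ differs from $s_{r,0}(w)$ by a factor
from~$B$.
 Therefore, for fixed $r$ and~$l$, the subgroup of $B'$ generated by $B$
and the $s_{r,l}(w)$, \,$w\in\Phi$, is the free product
$B*F(s_{r,l}(w))$.
 Apply Lemma~\ref{moves-lemma}(b) to each family
$(s_{r,l}(w))_{w\in\Phi}$.
 The result is a model
$$
 X''=\langle W''\mid s_{r,l-1}(w)\,c_{r,l}(w)\,s_{r,l}(w)^{-1}\rangle
$$
of a group $B''$.
 Here $W''$ is the wedge of $W$ and a finite rose, and $B''$ is
the amalgam of $B'$ with the groups
$A_{r,l}=\langle s_{r,l}\rangle*\Phi$.

 Finally, fix a pair $\tau=(r,l)$.
 Let $Z_\tau$, $D_\tau$, and $J_\tau$ be as in
Lemma~\ref{triangle-lemma}, for the coefficient~$c_{r,l}$ and the groups
$A'=A_{r,l-1}$, \,$A''=A_{r,l}$.
 There is an obvious cellular map $Z_\tau\rarrow X''$.
 The group $D_\tau$ embeds into $B'$, because the coefficient group
embeds into $B$ and the $s_{r,l-1}(w)$ are free over~$B$.
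 By Lemma~\ref{subamalgam-lemma}, the group $J_\tau$ embeds into~$B''$.
 By Corollary~\ref{pushout-cor}, gluing all the complexes
$\widehat Z_\tau$ to $X''$ along the $Z_\tau$ produces a model
$\widehat X$ of a group containing~$B''$.

 Every $2$-cell of $X''$ outside $W''$ comes from exactly one cell of
exactly one~$Z_\tau$.
 So $\widehat X$ is also obtained by gluing the complexes
$\widehat Z_\tau$ to $W''$ along the roses~$Z^1_\tau$.
 Retracting each $\widehat Z_\tau$ as in Lemma~\ref{triangle-lemma}(b),
we obtain the desired complex~$Y$.
 All the steps preserve faithfulness.
\end{proof}

\section{Switching Relations On and Off}

 From now on, $\Phi$ is the free group of rank three, and
$\chi\colon\Phi\rarrow\boZ^3$ is its abelianization map.
 We first show that any countable set of relations can be turned into
a part of a uniform family.
 Then we explain how to neutralize the remaining part.

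 Let $X_0$ be a complex with one vertex and finitely many edges.
 It may have arbitrarily many cells of higher dimensions.
 A complex $X=\langle X_0;\ z_i\mid R_j\rangle$ is \emph{countable
over~$X_0$} if there are at most countably many $z_i$ and~$R_j$, and
\emph{finite over~$X_0$} if there are finitely many.
 It is \emph{recursive over~$X_0$} if the edges $z_i$ are numbered and
an algorithm lists the words~$R_j$, one for each $2$-cell.

\begin{prop} \label{normal-form-prop}
 There are a complex $W_1$, finite over $X_0$, and a word $\rho$ in
coefficients on $W_1$ with the following property.
 Let $X$ be countable over $X_0$ and a $k$-model of a group~$E$.
 Then, for some subset $S\subset\Phi$, the complex
$$
 X_1=\langle W_1\mid\rho(w),\ w\in S\rangle
$$
is a $k$-model of a group $E_1\supset E$, and the coefficient groups
embed into~$E_1$.
 If $X$ is faithful, then so is~$X_1$.
 If $X$ is recursive over~$X_0$, then $S$ can be chosen decidable.
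 If $X=X_0$, then $S$ is empty.
\end{prop}

\begin{proof}
 Let $a_1$,~\dots, $a_e$ be the edges of~$X_0$.
 Add new edges $y_1$,~\dots, $y_e$ and the relations $y_ia_i^{-1}$, and
replace $a_i$ by $y_i$ in all the words~$R_j$.
 This does not change the homotopy type.
 Inserting cancelling pairs, assume that every $R_j$ has length at least
three.
 Apply Lemma~\ref{moves-lemma}(c) to all the $R_j$, written as products
of letters.
 Up to inversion, each new relation has the form $s'ys^{-1}$, where
$s'$, $y$, $s$ are edges outside~$X_0$, and different cells give
different words.

 Index all the edges outside $X_0$ as $y_i$, \,$i\in\boZ$, keeping
the names $y_1$,~\dots, $y_e$ and adding free generators for the unused
indices.
 Apart from the relations $y_ia_i^{-1}$, we now have the relations
$y_iy_jy_l^{-1}$ for $(i,j,l)$ in some subset $T\subset\boZ^3$.
 Split $y_i=m_in_i$ by Lemma~\ref{moves-lemma}(a), and apply
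Lemma~\ref{moves-lemma}(b) with $\Psi=\boZ$ to both families.
 Then $m_i=s^ims^{-i}$ and $n_i=t^int^{-i}$, as in the classical
construction of~\cite{HNN}, and the free groups $F(m,s)$ and $F(n,t)$
embed into the resulting group~$E_1$.
 Put
\begin{gather*}
 W_1=\langle X_0;\ m,s,n,t\mid m_in_ia_i^{-1},\ 1\le i\le e\rangle, \\
 \rho(w)=m_in_i\,m_jn_j\,n_l^{-1}m_l^{-1},
 \qquad\text{where } (i,j,l)=\chi(w).
\end{gather*}
 This is a product of the values of six coefficients, none of which
depends on~$X$.
 It remains to choose $S\subset\Phi$ mapping bijectively onto~$T$.

 In the recursive case, either $T$ is finite or an algorithm lists it
without repetitions.
 Lift the $N$-th triple effectively to an element of $\Phi$ of length
greater than~$N$.
 The set $S$ of these lifts is decidable.
\end{proof}

 In the next proposition, the loop $\kappa(w)$ is the switch controlling
the relation~$\rho(w)$.

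\begin{prop} \label{switch-prop}
 Let $X_1=\langle W_1\mid\rho(w),\ w\in S\rangle$ be a $k$-model
of~$E_1$, and let $W_2$ be a $k$-model of a group~$M$.
 Suppose given loops $\kappa(w)$ in~$W_2$, which are null-homotopic in
$W_2$ for $w\in S$ and have infinite order in $M$ for
$w\in\Phi\setminus S$.
 Let $X_2$ be obtained from the wedge of $W_1$, $W_2$, and a circle~$d$
by attaching, for all\/ $w\in\Phi$, two edges $b=b(w)$, \,$c=c(w)$ and
three $2$-cells
\begin{equation} \label{switch-relations}
 \kappa(w)\,b\,\kappa(w)^{-1}b^{-2},\qquad
 bcb^{-1}c^{-2},\qquad
 \rho(w)\,d\,\kappa(w)\,d^{-1}c^{-1}.
\end{equation}
 Then $X_2$ is a $k$-model of a group containing
$E_1*M*\langle d\rangle$.
 It is faithful if $X_1$ and $W_2$ are.
\end{prop}

\begin{proof}
 Let $w\in S$.
 Then the first relation is homotopic to~$b^{-1}$, and we eliminate~$b$.
 The second one becomes~$c^{-1}$, and we eliminate~$c$.
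 The third one becomes~$\rho(w)$.
 So attaching the cells with $w\in S$ gives, up to homotopy, the wedge of
$X_1$, $W_2$, and the circle~$d$.
 This is a model of $B_0=E_1*M*\langle d\rangle$.

 Let $w\notin S$.
 The subgroups $M$, $E_1$, and $dMd^{-1}$ generate their free product
in~$B_0$.
 The element $\kappa(w)\in M$ has infinite order.
 So does the element $\rho(w)\cdot d\kappa(w)d^{-1}\in E_1*dMd^{-1}$:
this is clear if $\rho(w)=1$ in~$E_1$, and otherwise it is a cyclically
reduced word of length two.
 Hence these two elements freely generate a subgroup of~$B_0$.

 Eliminating $c$ by the third relation, we see that the cells with
the index~$w$ form a copy of the complex $\Lambda$ from
Lemma~\ref{higman-lemma}(a).
 It is glued along its rose on $a$ and~$c$, which are sent to the two
elements above.
 Corollary~\ref{pushout-cor}, applied to all $w\notin S$ at once,
finishes the proof.
\end{proof}

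\section{Two Embedding Theorems}

 We keep the complex $X_0$ of the previous section.
 The two theorems below correspond to two ways of operating the switches.
 In the first one, this is done by the word problem of a finitely
presented group.

\begin{thm} \label{recursive-thm}
 Let $X$ be an aspherical complex, recursive over~$X_0$.
 Then there are an aspherical complex $Y$, finite over~$X_0$, and
an embedding $\pi_1X\rarrow\pi_1Y$ commuting with the maps
from\/~$\pi_1X_0$.
\end{thm}

 When $X_0$ is a point and $X$ has finitely many edges, this is
the theorem of Sapir~\cite[Theorem~1.1]{Sap}:
\emph{every finitely generated group with an aspherical recursive
presentation complex embeds into a group with a finite aspherical
presentation complex.}
 We deduce the general case from it.

\begin{proof}
 Put $k=\boZ$, and let $W_1$, $\rho$, and a decidable set $S$ be given
by Proposition~\ref{normal-form-prop}.
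 Take two copies $A=\langle x\rangle*\Phi$ and
$A'=\langle x'\rangle*\Phi$ of the free group of rank four, and put
$x(w)=wxw^{-1}\in A$ and $x'(w)=wx'w^{-1}\in A'$.
 The group
$$
 M_S=\langle A*A'\mid x(w)=x'(w),\ w\in S\rangle
$$
is an amalgam of $A$ and $A'$ over a free subgroup.
 Its displayed presentation is recursive, and the presentation complex
is aspherical by Corollary~\ref{pushout-cor}.
 For $w\notin S$, the elements $x(w)$ and $x'(w)$ lie outside
the amalgamated subgroup, so they are different in~$M_S$.

 By Sapir's theorem, $M_S$ embeds into the fundamental group $M$ of
a finite aspherical presentation complex~$W_2$.
 In particular, $M$ is torsion-free.
 The families $x(w)$ and $x'(w)$ are the values of two coefficients
on~$W_2$, whose groups $A$ and $A'$ embed into~$M$.
 Put $\kappa(w)=x(w)x'(w)^{-1}$.
 This loop is null-homotopic for $w\in S$ and has infinite order
otherwise.

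 By Proposition~\ref{switch-prop}, the complex $X_2$ is aspherical.
 Its fundamental group contains $\pi_1X$ and all the coefficient groups,
including the group $\langle d\rangle$ of the constant coefficient~$d$.
 Moreover, $X_2$ is the complex of a uniform system with the variables
$b$, $c$ and the three words~\eqref{switch-relations}.
 The base of this system is the wedge of $W_1$, $W_2$, and a circle,
so it is finite over~$X_0$.
 Now apply Proposition~\ref{uniform-prop}.
\end{proof}

 In the second theorem, the switches are operated by the choice of
a cover.
 No recursiveness is needed, and one complex $Y$ serves for all~$X$.

\begin{thm} \label{countable-thm}
 There is a complex $Y$, finite over~$X_0$, with the following property.
 If a group $E$ has a $k$-model which is countable over~$X_0$, then $Y$
is a $k$-model of a group containing~$E$.
 If $X_0$ is aspherical, then so is~$Y$.
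\end{thm}

\begin{proof}
 Take $W_1$ and $\rho$ from Proposition~\ref{normal-form-prop}.
 Consider the uniform system over the wedge of $W_1$ and a circle~$d$
with the variables $h_1$,~\dots, $h_4$, $b$, $c$.
 Its words are the four relations of the complex $H$ from
Lemma~\ref{higman-lemma}(b), together with the three
words~\eqref{switch-relations} for $\kappa=h_1$.
 Let $X'$ be the complex of this system, and let $Y$ be given by
Proposition~\ref{uniform-prop}.
 For every $w\in\Phi$, the complex $X'$ contains a copy $H(w)$ of~$H$.

 Given a $k$-model of $E$, choose $S$ by
Proposition~\ref{normal-form-prop}.
 Let $X_2$ be obtained from $X'$ by collapsing the subcomplex
$N=\bigvee_{w\in S}H(w)$ to the vertex.
 Then $X_2$ is the complex of Proposition~\ref{switch-prop} for
$W_2=\bigvee_{w\notin S}H(w)$ and $M=\pi_1W_2$.
 Indeed, $\kappa(w)$ is the constant loop for $w\in S$, and it is
the element $h_1(w)$ of infinite order for $w\notin S$.
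 So $X_2$ is a $k$-model of a group $B$ containing $E$ and
the coefficient groups.

 Consider the cover of $X'$ defined by the surjection
$\pi_1X'\rarrow\pi_1X_2\rarrow B$.
 The preimage of $N$ in this cover is a disjoint union of copies of~$N$.
 Collapsing each of them to a point gives the corresponding cover
of~$X_2$.
 As $N$ is acyclic, this does not change the homology.
 Hence $X'$ is a $k$-model of~$B$, and Proposition~\ref{uniform-prop}
applies.

 For the last assertion, run the argument for $k=\boZ$ and the faithful
model $X_0$ itself.
 Then $S$ is empty, nothing is collapsed, and all the models are
faithful.
\end{proof}

\section{Example: Free Burnside Groups}

 Consider a presentation
$E=\langle a_1,\dots,a_m\mid r_i^{n_i},\ i\in I\rangle$ in which every
word $r_i$ has order exactly $n_i\ge1$ in~$E$.
 We call the numbers $n_i$ the \emph{exponents}.
 For each~$i$ and each coset $g\langle r_i\rangle$, attach one disc to
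the Cayley graph along the loop labelled by $r_i^{n_i}$ and starting
at~$g$.
 The group $E$ acts on the resulting simply connected $2$-complex
$\Delta$.
 The action is free on the Cayley graph, and the stabilizer of a disc is
a finite cyclic group rotating it.

 We say that the presentation is \emph{combinatorially aspherical} if
$\Delta$ is contractible.
 Equivalently, the relators identify the relation module with
$\bigoplus_i\boZ[E/\langle r_i\rangle]$.
 The presentation is \emph{recursive} if an algorithm lists the pairs
$(r_i,n_i)$.

 Let $L(n)$ be the standard classifying space of $\boZ/n$, with one cell
in each dimension.
 Its edge is denoted by~$x_n$, and its $2$-cell is attached
along~$x_n^n$.

\begin{lem} \label{lens-lemma}
 Let $K$ be obtained from the rose on $a_1$,~\dots, $a_m$ by gluing,
for every~$i$, a copy $L_i$ of $L(n_i)$ with its edge mapped onto
the loop~$r_i$.
 Then $\pi_1K=E$, and the presentation is combinatorially aspherical if
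and only if $K$ is aspherical.
\end{lem}

\begin{proof}
 The $2$-skeleton of $K$ is the presentation complex of~$E$.
 Since $r_i$ has order~$n_i$, the universal cover of $K$ is obtained from
the Cayley graph by gluing one copy of the universal cover of $L_i$ for
each coset $g\langle r_i\rangle$.
 Each copy is contractible and is glued along its $1$-skeleton, which is
a circle.
 It is homotopy equivalent to a disc relative to this circle.
 So the universal cover of $K$ is homotopy equivalent to~$\Delta$.
\end{proof}

\begin{thm} \label{proper-powers-thm}
 Let $E$ be a group with a recursive combinatorially aspherical
presentation whose exponents are bounded.
 Then $E$ embeds into a group $G$ with a finite combinatorially
aspherical presentation.
 In particular, $G$ acts properly and cocompactly on a contractible
$2$-complex.
\end{thm}

\begin{proof}
 Let $X_0$ be the wedge of the complexes $L(n)$, one for each number~$n$
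occurring as an exponent.
 It has finitely many edges.
 The complex
$$
 X=\langle X_0;\ a_1,\dots,a_m,\ z_i\mid
 z_ix_{n_i}z_i^{-1}r_i^{-1},\ i\in I\rangle
$$
is recursive over~$X_0$.
 We claim that it is aspherical, and that $\pi_1X$ contains $E$ and
$\pi_1X_0$.

 Attach to $K\vee X_0$ the cylinders $L_i\times[0,1]$, mapping the end
$L_i\times\{0\}$ to $K$ as in Lemma~\ref{lens-lemma} and identifying
the other end with $L(n_i)\subset X_0$.
 Both attaching maps are injective on the fundamental groups.
 By Proposition~\ref{gluing-prop}, the resulting complex $X^+$ is
aspherical, and $\pi_1X^+$ is a multiple HNN extension of
$E*\pi_1X_0$.
 The cells of $K$ of dimensions at least two are the cells of such
dimensions in the ends $L_i\times\{0\}$, and each of them meets one
cylinder only.
 Therefore, we can retract every cylinder onto the union of
$L_i\times\{1\}$ and the cylinder over the $1$-skeleton of~$L_i$.
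 This is a deformation retraction of $X^+$ onto~$X$, proving the claim.

 Theorem~\ref{recursive-thm} provides an aspherical complex $Y$, finite
over~$X_0$, such that $G=\pi_1Y$ contains~$\pi_1X$ and every $x_n$ still
has order~$n$ in~$G$.
 The $2$-skeleton of $Y$ gives a finite presentation of~$G$, with
the relators $x_n^n$ and finitely many relators to which we assign
the exponent~$1$.
 The complex attached to this presentation by Lemma~\ref{lens-lemma}
differs from $Y$ only in that some discs are replaced by copies of
the contractible complex~$L(1)$.
 So it is aspherical, and the presentation is combinatorially aspherical.
\end{proof}

 Let $B(m,n)$ be the free group of rank $m\ge2$ in the variety of
groups of exponent~$n$.
 We use the following results from Ol'shanskii's proof of
the Novikov--Adian theorem; see~\cite{Ol82} and
\cite[\S\S18, 19, and~32]{Ol}.
 For every sufficiently large odd~$n$, the group $B(m,n)$ is infinite and
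has a presentation $\langle a_1,\dots,a_m\mid r_i^n\rangle$, where
the words~$r_i$, called the periods, have order~$n$ and the relation
module is $\bigoplus_i\boZ[B(m,n)/\langle r_i\rangle]$.
 The periods are selected rank by rank, and the selection can be made
algorithmically (cf.~\cite{Iv}).
 So this presentation is recursive and combinatorially aspherical.

\begin{cor} \label{burnside-cor}
 For every $m\ge2$ and every sufficiently large odd~$n$, the infinite
torsion group $B(m,n)$ embeds into a finitely presented group $G$ acting
properly and cocompactly on a contractible $2$-complex.
 The group $G$ is of type $F_\infty$ and of type\/ $\FP$ over\/~$\boQ$,
and\/ $\cd_\boQ G\le2$.
\end{cor}

\begin{proof}
 Apply Theorem~\ref{proper-powers-thm}.
 The classifying space $Y$ in its proof has finitely many cells in each
dimension.
 The rational chain complex of $\Delta$ is a resolution of~$\boQ$ of
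length two by finitely generated projective $\boQ G$-modules.
\end{proof}

\section{Example: Locally Finite Groups}

 The finite subgroups of the groups in the previous section have bounded
orders, by Kropholler's theorem.
 Now we take $k=\boQ$, and this restriction disappears.

\begin{lem} \label{rational-model-lemma}
 Any countable group $E$ with\/ $\cd_\boQ E\le2$ has a countable
two-dimensional\/ $\boQ$-model with one vertex.
\end{lem}

\begin{proof}
 Choose a countable generating family, and let $\Gamma$ be the Cayley
graph.
 The module $P=H_1(\Gamma;\boQ)$ is a second syzygy of~$\boQ$, so it is
a countably generated projective $\boQ E$-module.
 Add countably infinitely many generators representing the identity.
 This replaces $P$ by its direct sum with a free module of countably
infinite rank, which is free by the Eilenberg swindle.
 Choose a basis of the new module $H_1(\Gamma;\boQ)$.
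 After rescaling, its elements are represented by loops at the base
vertex of~$\Gamma$.
 Attach $2$-cells to the rose $\Gamma/E$ along these loops.
 The cover of the resulting complex with the deck group $E$ is
$\boQ$-acyclic.
\end{proof}

\begin{thm} \label{rational-thm}
 There is a finite aspherical $2$-complex $Y$ such that the following
conditions on a group $E$ are equivalent:
\begin{enumerate}
\item $E$ is countable and\/ $\cd_\boQ E\le2$;
\item $E$ embeds into the deck group of a\/ $\boQ$-acyclic regular cover
of~$Y$;
\item $E$ embeds into a group $G$ of type\/ $\FP$ over\/~$\boQ$ with\/
$\cd_\boQ G\le2$.
\end{enumerate}
\end{thm}

\begin{proof}
 Let $Y$ be given by Theorem~\ref{countable-thm} for the one-point
complex~$X_0$.

 (1)~$\Longrightarrow$~(2)
 Combine Theorem~\ref{countable-thm} with
Lemma~\ref{rational-model-lemma}.

 (2)~$\Longrightarrow$~(3)
 The rational chain complex of the cover is a resolution of~$\boQ$ of
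length two by finitely generated free modules over the group algebra of
the deck group.

 (3)~$\Longrightarrow$~(1)
 The group $G$ is finitely generated, and the cohomological dimension
does not increase on passing to a subgroup.
\end{proof}

\begin{cor} \label{locally-finite-cor}
 There is a group of type\/ $\FP$ over\/~$\boQ$ and of rational
cohomological dimension two that contains every countable locally finite
group.
\end{cor}

\begin{proof}
 Hall~\cite{Hall} constructed a countable locally finite group $U$
containing all the countable locally finite groups.
 Being the union of a chain of finite subgroups, $U$ acts on a tree with
finite stabilizers.
 So $\cd_\boQ U\le1$, and Theorem~\ref{rational-thm} applies.
 The dimension of the resulting group is exactly two by
Remark~\ref{final-remarks}(1).
\end{proof}

\begin{rems} \label{final-remarks}
 (1)~The dimension two is the least possible in
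Corollaries~\ref{burnside-cor} and~\ref{locally-finite-cor}.
 A finitely generated group of rational cohomological dimension at most
one is virtually free by Dunwoody's theorem~\cite{Dun}, so its torsion
subgroups are finite.

 (2)~The group in Corollary~\ref{locally-finite-cor} cannot be chosen
finitely presented.
 Indeed, by the theorem of Leary and Nucinkis~\cite{LN}, a group of
type $\FP_n$ over~$\boZ$ and of rational cohomological dimension~$n$ has
a bound on the orders of its finite subgroups.

 (3)~Our complexes carry no curvature bound.
 So the results of this paper do not decide whether a CAT(0) group can
have an infinite torsion subgroup.
\end{rems}

\appendix

\section*{Appendix. Generalities on Graphs of Spaces}
\setcounter{section}{1}
\setcounter{thm}{0}

 The background on graphs of groups and graphs of spaces can be found
in~\cite{Ser,SW}.
 For aspherical complexes, the following proposition is classical, and
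the usual proof works for models.

\begin{prop} \label{gluing-prop}
 Let $X$ be the total space of a connected graph of spaces whose vertex
spaces $X_v$ and edge spaces $X_e$ are $k$-models of groups $G_v$
and~$G_e$.
 Assume that the attaching maps induce injective homomorphisms
$G_e\rarrow G_v$.
 Then $X$ is a $k$-model of the fundamental group $G$ of this graph of
groups.
 It is faithful if all the models $X_v$ are faithful.
\end{prop}

\begin{proof}
 Van Kampen's theorem gives a surjection $\pi_1X\rarrow G$.
 If the $X_v$ are faithful, then the standard presentations of the two
groups coincide, since $\pi_1X_e$ maps onto~$G_e$.

 The groups $G_v$ and $G_e$ embed into~$G$.
 Hence the preimage of $X_v$ in the corresponding cover of $X$ is
a disjoint union, indexed by $G/G_v$, of copies of the $k$-acyclic cover
of~$X_v$.
 The same holds for the edge spaces.
 So the cover of $X$ is a graph of $k$-acyclic spaces over
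the Bass--Serre tree.
 By the Mayer--Vietoris sequence, it has the homology of this tree.
\end{proof}

\begin{cor} \label{pushout-cor}
 Let $X$, $Z_\tau$, and $X_\tau$ be $k$-models of groups $B$, $J_\tau$,
and~$B_\tau$, where $\tau$ ranges over some set.
 Suppose given based cellular maps
$X\longleftarrow Z_\tau\rarrow X_\tau$ inducing embeddings of $J_\tau$
into $B$ and~$B_\tau$.
 Assume that, for every~$\tau$, one of the two maps is the inclusion of
a subcomplex.
 Then the complex obtained by gluing the $X_\tau$ to $X$ along
the $Z_\tau$ is a $k$-model of the amalgam of $B$ with the $B_\tau$ over
the~$J_\tau$, provided that either there is only one~$\tau$ or all
the maps $Z_\tau\rarrow X_\tau$ are such inclusions.
 It is faithful if $X$ and the $X_\tau$ are.
\end{cor}

\begin{proof}
 In both cases this is a pushout along an inclusion of CW complexes.
 It is homotopy equivalent to the union of the double mapping cylinders,
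to which Proposition~\ref{gluing-prop} applies.
\end{proof}

\begin{lem} \label{subamalgam-lemma}
 Let $B''$ be the amalgam of a group $B'$ with finitely many groups
$A_\sigma$ over subgroups $C_\sigma\subset B'$.
 Let $D\subset B'$ be a subgroup containing $C_\sigma$ and
$C_{\sigma'}$ for two different indices $\sigma$, $\sigma'$.
 Then the natural homomorphism
$A_\sigma*_{C_\sigma}D*_{C_{\sigma'}}A_{\sigma'}\rarrow B''$ is
injective.
\end{lem}

\begin{proof}
 A reduced word in $A_\sigma*_{C_\sigma}D$ is also reduced in
$A_\sigma*_{C_\sigma}B'$, so the former group embeds into the latter one.
 Repeat the argument for the amalgamation with~$A_{\sigma'}$.
 The remaining amalgamations only enlarge the group.
\end{proof}

\end{document}
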